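\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\mathbf g}
\newcommand{\bk}{\mathbf k}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Lie}{\mathcal L}
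\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}

\title[Spherical and rotating relativistic star clusters]{Linear stability of spherical and slowly rotating relativistic star clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the linearized Einstein--Vlasov system beyond spherical symmetry. For every isotropic spherical cluster that decreases with particle energy, at any redshift, nonradial perturbations remain bounded modulo changes of coordinates. Every growing mode is therefore radial. The King model and the polytropes of index $0<k<3/2$ are stable under all perturbations up to the first critical point of the mass. We construct rotating clusters near each spherical one. Near the stable clusters just named, every axisymmetric cluster that decreases with particle energy is stable under axisymmetric perturbations. The proof subtracts from the density the change forced by the particle invariants and reduces the conserved energy to a form in the gravitational variables.
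\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Can a relativistic star cluster be upset by a change of shape, or by a little spin? A cluster is a stationary solution of the Einstein--Vlasov system. In spherical symmetry the matter determines the metric, and much is known about radial perturbations. Without this symmetry the particles exchange energy with gravitational waves, and the gravitational part of the quadratic energy has infinitely many directions of each sign. Rein's review records that the rigorous theory had been confined to the spherical class \cite[\S1]{Rein}. We leave that class in two steps. First, an isotropic spherical cluster that decreases with particle energy is stable under all nonradial perturbations, however relativistic it is. Second, if it also passes a radial test, then all nearby axisymmetric clusters of this monotone type are stable under axisymmetric perturbations. These include clusters with nonzero angular momentum. To our knowledge no stability theorem was available for such solutions.

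By stability we mean a bound, uniform in time, on the energy norm of a solution of the linearized equations modulo changes of coordinates. It is an a priori bound that holds in every gauge. We do not treat the Cauchy problem or nonlinear stability.

For Newtonian clusters the nonradial statement is Antonov's second law \cite{Antonov}. Lynden-Bell and Sanitt compared the energy with a Schr\"odinger operator \cite{LBS}, and Lemou, M\'ehats and Rapha\"el proved nonlinear stability without symmetry \cite{LMR}. In relativity Ipser and Thorne set up the radial theory \cite{IT}, and Ipser compared a cluster with the fluid star of the same density \cite{Ipser}. Had\v zi\'c and Rein proved radial linear stability at small redshift \cite{HR}. Had\v zi\'c, Lin and Rein proved radial instability at large redshift and a rigorous comparison with fluid stars \cite{HLR}. Nonradial modes were studied formally by Ipser and Semenzato for clusters \cite{IS} and by Detweiler and Ipser for fluids \cite{DI}. K\"unzle and Savage showed that spherical fluid stars have no static nonspherical deformations \cite{KS}. Andr\'easson, Kunze and Rein constructed rotating clusters near the Newtonian limit \cite{AKR}. Abrahams, Cook, Shapiro and Teukolsky evolved rotating clusters numerically \cite{ACST}.

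Our plan comes from the work of Holmer and Zhang on plasma pinches \cite{HZ}, which builds on Lin and Strauss \cite{LS} and Lin \cite{Lin}. They use the momentum conserved along a symmetry to correct the perturbed density, split the energy by velocity parity, and reduce it to the field. A derivative of the equilibrium then controls the angular harmonics, and one conservation law removes the remaining negative direction. Each step has a counterpart here. The new difficulty is that the field is a metric, whose reduced energy is indefinite. We use the freedom in the lapse and the coordinates to cancel its negative square in every nonradial harmonic. The Hamiltonian form of the system is due to Arnowitt, Deser and Misner \cite{ADM} and, with collisionless matter, to Kandrup and O'Neill \cite{KO}. The quadratic energy is the canonical energy used by Hollands and Wald \cite{HW}. Maximal slicing is known to make its kinetic part positive for fluid stars \cite{PSW}.

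Section~\ref{sec:frame} derives the corrected equations and reduces the energy. Section~\ref{sec:sph} proves stability of spherical clusters without symmetry (Theorem~\ref{thm:sph}) and verifies the radial test for the King model and the polytropes. Section~\ref{sec:rot} proves stability of rotating clusters (Theorem~\ref{thm:rot}). Appendix~\ref{app} constructs them near any of the spherical clusters.

\subsection*{Disclosure of AI assistance}
This paper was written by an AI system, without computer algebra or numerical checks. The older literature is described from memory.

\section{Corrected density and energy for the Einstein--Vlasov equations}\label{sec:frame}

An axisymmetric metric conserves the angular momentum of each particle, even when it depends on time. In canonical variables a perturbation therefore disturbs the equilibrium profile only through the particle energy. We subtract this effect from the density.

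\subsection{Stationary clusters}
The speed of light, the particle mass and $16\pi$ times Newton's constant equal one. On $\R\times\R^3$ write
\[
 \bg=-N^2dt^2+\gamma_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad N=e^U .
\]
A particle with canonical momentum $p$ has energy and angular momentum
\[
 E=N(1+\gamma^{ij}p_ip_j)^{1/2}-\beta^ip_i,\qquad L=x^1p_2-x^2p_1 .
\]
Let $\Pi$ be the momentum conjugate to $\gamma$, and put $Z=(\gamma,\Pi,U,\beta)$. With $\mathsf q(\Pi)=|\Pi|_\gamma^2-\frac12(\tr_\gamma\Pi)^2$, set
\begin{equation}\label{eq:H}
 H_0[Z]=\int\Big(\frac{N\mathsf q(\Pi)}{\sqrt{\det\gamma}}-N\sqrt{\det\gamma}\,\Scal_\gamma+\Pi^{ij}(\Lie_\beta\gamma)_{ij}\Big)dx
\end{equation}
and $H=H_0+\iint EF\,dx\,dp$. The Einstein--Vlasov system for $Z$ and the density $F(t,x,p)$ is
\begin{equation}\label{eq:EV}
 \gamma_t=\frac{\delta H}{\delta\Pi},\qquad \Pi_t=-\frac{\delta H}{\delta\gamma},\qquad
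 \frac{\delta H}{\delta U}=\frac{\delta H}{\delta\beta}=0,\qquad F_t+\{F,E\}=0 .
\end{equation}
Variations have compact support, so divergences in \eqref{eq:H} can be discarded. We measure stationary metrics in the space $\cW$ with norm $\sum_{j\le2}\|\jx^j\partial^j\bk\|_{L^4(\R^3)}$. This norm controls $\jx^{3/4}|\bk|$ and $\jx^{7/4}|\partial\bk|$.

\begin{assumption}[Cluster]\label{ass:cluster}
Fix $E_1<1$. A cluster is a time-independent solution of \eqref{eq:EV} with $\bg\in C^2$, $|\beta|_\gamma<N$, and $\bg$ minus the Minkowski metric in $\cW$. Its density is
\[
 F=\mu(E,L)=\int_E^1w(e,L)\,de,\qquad \|w\|:=\int_0^1\sup_L|w(e,L)|\,de<\infty,
\]
where $w\ge0$ is continuous in $L$ and vanishes for $e>E_1$. Either $w$ is independent of $L$, or $\bg$ is invariant under rotations about the $x^3$ axis. In the second case perturbations and changes of coordinates are axisymmetric.
\end{assumption}

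The distance between two clusters is $\|\bg-\tilde\bg\|_\cW+\|w-\tilde w\|$. Nearby clusters are supported in a common compact set of phase space, since $E\ge(N-|\beta|_\gamma)(1+|p|_\gamma^2)^{1/2}$. With $G(E,L)=\int_E^1\mu(e,L)\,de$, a cluster is a critical point of
\[
 \cS[Z]=H_0[Z]-\iint G(E,L)\,dx\,dp .
\]
Let $\cQ$ be the Hessian of $\cS$ there, and write $\cQ[z]=\cQ(z,z)$. A variation of $Z$ is denoted by
\[
 z=(h,P,u,X)\in\cZ=\dot H^1\times L^2\times\dot H^1\times\dot H^1 ,
\]
where $\dot H^1$ is the completion of $C_c^\infty(\R^3)$ in $\|\nabla\cdot\|_2$. We split $z=d+\nu$ into the data $d=(h,P)\in\cD=\dot H^1\times L^2$ and the lapse and shift $\nu=(u,X)$. The corresponding variations of $\bg$ and $E$ are $\bk$ and $\delta E[z]$. Put
\[
 \cK=L^2(\{w>0\},w^{-1}dx\,dp),\qquad \Gamma z=w\,\delta E[z],\qquad D=\{\cdot,E\}.
\]
Brackets $\ip\cdot\cdot$ denote the product of $\cK$. The particle flow preserves $dx\,dp$ and $w$, so its generator $D$ is skew-adjoint on $\cK$.

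\begin{lemma}[Dependence on the cluster]\label{lem:cont}
The forms $\cQ$ and $\ip{\Gamma\cdot}{\Gamma\cdot}$ are bounded on $\cZ$ and depend continuously, in norm, on the cluster. The terms of $\cQ$ that contain an undifferentiated factor $\bk$ are compact.
\end{lemma}
\begin{proof}
Modulo a divergence, the density in \eqref{eq:H} is a quadratic form in $(\partial\bg,\Pi)$ with coefficients smooth in $\bg$. In its Hessian each undifferentiated $\bk$ is accompanied by a factor $\partial\bg$ or $\Pi$, which is $O(\jx^{-7/4})$. Hardy's inequality and Rellich's theorem give the assertions for this part.

The matter terms are integrals over a fixed ball of quadratic forms in $\bk(x)$. Their coefficients are integrals in $p$ of $\mu$ or $w$ times smooth functions of $(\bg(x),p)$. The function $p\mapsto E$ is strictly convex with a nondegenerate minimum. Hence the measure $dS/|\nabla_pE|$ on $\{E=e\}$ has mass $O((e-\min E)_+^{1/2})$ and varies continuously with $e$ and $\bg(x)$. By the coarea formula and dominated convergence the coefficients are continuous in $(x,\bg(x),w)$. Approximating $w$ by smooth functions also shows that $\int G\,dp$ is $C^2$ in $\bg(x)$.
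\end{proof}

\subsection{Conserved angular momentum and the particle equation}
Let $f\in\cK$ be the perturbation of $F$. The corrected density is $g=f+\Gamma z$.

\begin{proposition}[Corrected equations]
The linearization of \eqref{eq:EV} is
\begin{align}
 g_t+Dg&=\Gamma z_t,\label{eq:g}\\
 \int(h_t\cdot\tilde P-P_t\cdot\tilde h)\,dx&=\cQ(z,\tilde z)+\ip g{\Gamma\tilde z}\qquad(\tilde z\in C_c^\infty).\label{eq:z}
\end{align}
\end{proposition}
\begin{proof}
Either $\mu$ is independent of $L$ or $\{L,\delta E\}=0$. In both cases $\{\mu,\delta E\}=D(w\,\delta E)$, so $f_t+Dg=0$. The Hessian of $H$ in $Z$ at fixed $F$ is $\cQ+\ip{\Gamma\cdot}{\Gamma\cdot}$. The variation of $F$ adds $\ip f{\Gamma\tilde z}$.
\end{proof}

A \emph{solution} on an interval $I\ni0$ is a pair $(z,g)\in C^1(I;\cZ\times\cK)$ satisfying \eqref{eq:g}--\eqref{eq:z}, with $g(t)$ in the domain of $D$. No gauge condition is imposed. Its data at time $t$ are $\Psi=(h,P,f)\in\cD\times\cK$. Testing \eqref{eq:z} with a lapse and shift gives the constraints
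\begin{equation}\label{eq:con}
 \cQ(z,\nu)+\ip g{\Gamma\nu}=0\qquad\text{for all }\nu .
\end{equation}

\begin{proposition}[Two conserved quantities]\label{prop:cons}
Along a solution, $\cE=\cQ[z]+\|g\|^2$ and $\cM=\iint Ef\,dx\,dp$ are constant.
\end{proposition}
\begin{proof}
Testing \eqref{eq:z} with $\tilde P$ shows that $h_t\in L^2$. By density we may then take $\tilde z=z_t$, and the left side vanishes. Equation \eqref{eq:g} gives $\ip g{\Gamma z_t}=\ip g{g_t}$, so $\cE$ is constant. Finally $f_t=-Dg$ and $wE\in\ker D$.
\end{proof}

\subsection{Which perturbations are changes of coordinates?}
Let $\Xi$ consist of the time-independent fields $\xi=\tau\partial_t+Y$ with $\nabla\xi\in\dot H^1$, normed by $\|\nabla^2\xi\|_2+|\xi(0)|$. They satisfy $|\xi|\le C\jx^{1/2}$. For a stationary metric let $\Pi[\bg]$ solve $\delta H_0/\delta\Pi=0$, and let $\cI[\bg]$ be the value of $\cS$ at this momentum. Completing the square gives
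\begin{equation}\label{eq:I}
 \cS=\cI[\bg]+\int\frac{N\mathsf q(\Pi-\Pi[\bg])}{\sqrt{\det\gamma}}\,dx,\qquad
 \cI[\bg]=-\int\Scal_\bg\sqrt{-\det\bg}\,dx-\iint G\,dx\,dp .
\end{equation}
Let $z_\xi=d_\xi+\nu_\xi$ be the variation with $\bk=\Lie_\xi\bg$ and $P=\delta\Pi[\bk]$.

\begin{lemma}[Noether identity]\label{lem:noether}
The map $\xi\mapsto z_\xi$ is bounded from $\Xi$ to $\cZ$ and depends continuously on the cluster. Moreover $\cQ(z_\xi,\cdot)=0$ and $\ip{\Gamma z_\xi}{wE}=0$.
\end{lemma}
\begin{proof}
The first assertion follows from $\nabla\xi\in L^6$, $\partial\bg\in L^3$ and $\|\jx^{1/2}\partial^2\bg\|_2\le C\|\jx^2\partial^2\bg\|_4$. The other two are local, so let $\xi\in C_c^\infty$. Along a geodesic the derivative of $\xi^\alpha p_\alpha$ in proper time is $\frac12(\Lie_\xi\bg)_{\alpha\beta}p^\alpha p^\beta$. Varying the mass shell relation at fixed $(x,p)$ therefore gives
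\[
 \delta E[z_\xi]=-D(Y\cdot p-\tau E).
\]
The integral of this function against any invariant of the flow vanishes. The invariant $wE$ gives the last assertion. The invariant $\mu$, together with the Bianchi identity, gives
\begin{equation}\label{eq:bianchi}
 \cI'[\bg](\Lie_\xi\bg)=0 .
\end{equation}
This holds for all nearby stationary metrics with the prescribed symmetry, critical or not. We verify it for smooth metrics and pass to the limit in $\cW$. Differentiating \eqref{eq:bianchi} at the cluster and using \eqref{eq:I} gives $\cQ(z_\xi,\cdot)=0$. In the axisymmetric case the test field can first be averaged over rotations.
\end{proof}

Thus $(z_\xi,0)$ is a stationary solution. We call its data $\Psi_\xi=(d_\xi,-\Gamma z_\xi)$ \emph{pure gauge}, and put
\[
 [\Psi]=\inf_{\xi}\|\Psi-\Psi_\xi\|_{\cD\times\cK}.
\]
A cluster is \emph{linearly stable} in a class of perturbations if $[\Psi(t)]\le C[\Psi(0)]$ for every solution in the class, with $C$ independent of the solution and of $t$.

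\subsection{Reducing the energy to the gravitational field}
Both $H_0$ and $E$ are affine in $(N,\beta)$, so
\begin{equation}\label{eq:nunu}
 \cQ(\nu,\tilde\nu)=-\ip{\Gamma\nu}{\Gamma\tilde\nu}.
\end{equation}
Consequently the substitution $(z,g)\mapsto(z+\nu,g+\Gamma\nu)$, which fixes $\Psi$, preserves the constraints. When they hold it also preserves $\cE$. Discarding the square of the corrected density gives
\begin{equation}\label{eq:V}
 \cE\ge V(d):=\sup_\nu\cQ[d+\nu].
\end{equation}
Fix a radial cutoff $\chi$ equal to one on a large ball containing the matter, and let $\nu_\chi=(\chi,\chi\beta)$. Then $\Gamma\nu_\chi=wE$, and \eqref{eq:con} expresses $\cM$ through the field,
\begin{equation}\label{eq:M}
 \cM=-\cQ(z,\nu_\chi)-\ip{\Gamma z}{\Gamma\nu_\chi}=:\cM(d).
\end{equation}
The middle expression is independent of $\nu$ by \eqref{eq:nunu}. It is continuous in the cluster by Lemma~\ref{lem:cont}. Subtracting $\Psi_\xi$ changes neither the constraints nor $\cE$ nor $\cM$.

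\begin{proposition}[Stability test]\label{prop:test}
Suppose that for all data in a given class there is $\xi$ such that $\tilde d=d-d_\xi$ satisfies
\begin{equation}\label{eq:coer}
 V(\tilde d)+C_0\cM(\tilde d)^2\ge c\|\tilde d\|^2 ,
\end{equation}
with fixed constants $c,C_0>0$. Then the cluster is linearly stable in this class. Data that satisfy the constraints and have $\cE=\cM=0$ are pure gauge. So are the data of every mode $e^{\lambda t}(z,g)$ with $\operatorname{Re}\lambda\ne0$.
\end{proposition}
\begin{proof}
Write $\Psi-\Psi_\xi=(\tilde d,\tilde f)$. We have $\|\tilde f+\Gamma\tilde d\|^2=\cE-\cQ[\tilde d]$. Together with \eqref{eq:V} and \eqref{eq:coer} this gives
\[
 \|\Psi-\Psi_\xi\|^2\le C(\cE+C_0\cM^2).
\]
Conversely $|\cE|+\cM^2\le C[\Psi]^2$ by gauge invariance. Proposition~\ref{prop:cons} now gives stability in both time directions. For a mode, apply this to the real and imaginary parts. Then $e^{t\operatorname{Re}\lambda}[\Psi(0)]$ is bounded on $\R$, so $[\Psi(0)]=0$ and $\cE=\cM=0$ for both parts.
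\end{proof}

\section{The spherical cluster}\label{sec:sph}

\begin{assumption}[Isotropic cluster]\label{ass:iso}
The cluster is static, spherically symmetric and not vacuum, with
\[
 \bg_0=-e^{2U}dt^2+\psi^4\delta,\qquad F=\varphi(E)=\phi(1-E/E_0),\qquad 0<E_0<E_1 .
\]
The function $\phi$ is continuous, vanishes on $(-\infty,0]$, and is $C^1$ with $\phi'>0$ on $(0,1]$.
\end{assumption}

With $\langle v\rangle=(1+|v|^2)^{1/2}$, the density and pressure are the $C^1$ functions
\[
 \rho(U)=\int\langle v\rangle\varphi(e^U\langle v\rangle)\,dv,\qquad
 \wp(U)=\frac13\int\frac{|v|^2}{\langle v\rangle}\varphi(e^U\langle v\rangle)\,dv .
\]
They satisfy $\wp_U=-(\rho+\wp)$, and $\rho_U<0$ in the occupied ball $\{U<\log E_0\}$. The functions $U,\psi$ belong to $C^{2,1/2}$ and have their Schwarzschild form outside this ball. Integration by parts gives $\iint G\,dx\,dp=\int N\wp\,dV_\gamma$ when $\beta=0$.

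The reflection $(\Pi,\beta,p)\mapsto-(\Pi,\beta,p)$ preserves $\cS$. It splits the Hessian as
\begin{equation}\label{eq:split}
 \cQ[z]=\cQ_+[h,u]+\cQ_-[P,X],\qquad \cQ_-[P,0]=2\int N\psi^{-6}\mathsf q(P)\,dx .
\end{equation}
Rotations split each variable further into components of degree $\ell\ge0$, which are orthogonal for $\cQ$. Degree zero is the spherical mean. We call a perturbation \emph{nonradial} if this mean vanishes.

\subsection{The nonradial harmonics}
Put $\hat\gamma=e^{2U}\gamma$ and $W(U)=\frac12e^{-2U}\wp(U)$. The conformal transformation law shows that $\cQ_+$ is the Hessian of
\begin{equation}\label{eq:conf}
 \int\big(-\Scal_{\hat\gamma}+2|dU|^2_{\hat\gamma}-2W(U)\big)\,dV_{\hat\gamma}.
\end{equation}
For the cluster write $\hat\gamma=\Lambda^2\delta=ds^2+R(s)^2\Omega$, where $\Lambda=N\psi^2$ and $\Omega$ is the unit round metric. In this subsection a prime denotes $\partial_s$, and $y=U'$. The static equations are
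\begin{equation}\label{eq:static}
 R'^2=1+R^2(y^2+W),\qquad R''=R(W-y^2),\qquad (R^2y)'=-\tfrac12R^2W_U .
\end{equation}
Thus $R'\ge1$, and $R$ is comparable to $s$. Since $-2W_U=e^{-2U}(\rho+3\wp)$, we have $y>0$ and $|y'|\le Cy/s$. The first two equations give
\begin{equation}\label{eq:RR}
 (R'/R)'=-R^{-2}-2y^2 .
\end{equation}
Divide the third equation by $R^2$ and differentiate. By \eqref{eq:RR},
\begin{equation}\label{eq:ground}
 -R^{-2}(R^2y')'+\big(2R^{-2}+4y^2-\tfrac12W_{UU}\big)y=0 .
\end{equation}
This positive solution comes from translating the cluster.

\begin{lemma}[Three squares]\label{lem:squares}
Let $h,u\in\dot H^1$. Suppose that $e^{2U}h+2u\hat\gamma=2R^2(\omega\Omega+\Sigma)$, where $\Sigma$ is tangent to the spheres and trace-free. Then
\begin{equation}\label{eq:squares}
 \cQ_+[h,u]=4\iint\Big\{\tfrac12R^2|\Sigma'|_\Omega^2-R^2(\omega'+2yu)^2
 +R^2\Big(u'-\frac{y'}yu\Big)^2+|\nabla_\Omega u|^2-2u^2\Big\}\,ds\,d\Omega .
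\end{equation}
\end{lemma}
\begin{proof}
Both sides are continuous on $\dot H^1$ by Hardy's inequality. We may therefore take $\omega,\Sigma,u$ smooth with compact support in $s>0$. At a critical point the Hessian can be computed along any curve with the given tangent. We use
\[
 U+\epsilon u,\qquad ds^2+\cR^2\,\Omega\exp(2\epsilon\Sigma),\qquad \cR=R(1+\epsilon\omega).
\]
The spheres of constant $s$ have area form $\cR^2d\Omega$ and mean curvature $\theta=2\cR'/\cR$. The trace-free part of their second fundamental form $\mathrm{II}$ is $\epsilon\Sigma'+O(\epsilon^2)$. The ambient scalar curvature is that of the spheres minus $2\theta'+\theta^2+|\mathrm{II}|^2$. Integrate by parts and apply the Gauss--Bonnet theorem. Up to a constant, \eqref{eq:conf} becomes
\[
 2\iint\big\{-\cR'^2+\cR^2\big(\tfrac12|\mathrm{II}^{\rm tf}|^2+|dU|^2-W\big)\big\}\,ds\,d\Omega .
\]
The coefficient of $\epsilon^2$ in the braces is
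\[
 -((R\omega)')^2+|\nabla_\Omega u|^2+R^2\big(\tfrac12|\Sigma'|^2+u'^2+4y\omega u'+(y^2-W)\omega^2-2W_U\omega u-\tfrac12W_{UU}u^2\big).
\]
Integrate by parts using \eqref{eq:static}. The terms containing $\omega$ reduce to
\[
 -R^2\omega'^2-4R^2yu\omega'=-R^2(\omega'+2yu)^2+4R^2y^2u^2 .
\]
Finally \eqref{eq:ground} gives
\[
 \int R^2\big(u'^2+(4y^2-\tfrac12W_{UU})u^2\big)\,ds=\int\big(R^2(u'-y'u/y)^2-2u^2\big)\,ds .\qedhere
\]
\end{proof}

The supremum in \eqref{eq:V} allows us to choose $u$. We choose it, together with the coordinates, to cancel the negative square.

\begin{proposition}[Nonradial positivity]\label{prop:nonrad}
If $h\in\dot H^1$ has degree $\ell\ge1$, there is $u\in\dot H^1$ of degree $\ell$ with $\cQ_+[h,u]\ge0$. The inequality is strict unless $h=\Lie_Y\gamma$ for some $Y\in\Xi$.
\end{proposition}
\begin{proof}
At fixed degree, a tensor lies in $\dot H^1$ exactly when each orthonormal component $c$ has $c,sc'\in L^2(ds\,d\Omega)$. Put $A=\frac12e^{2U}h(\partial_s,\partial_s)$ and $\omega_0=\frac14R^{-2}e^{2U}\tr_\Omega h$. Let $B$ be the field on the unit sphere that is $\Omega$-dual to $e^{2U}h(\partial_s,\cdot)$.

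We seek $u$ and $Y=\alpha\partial_s+\zeta$, with $\zeta$ tangent to the spheres, such that Lemma~\ref{lem:squares} applies to $(h+\Lie_Y\gamma,\tilde u)$, where $\tilde u=u+y\alpha$. This means
\begin{equation}\label{eq:choice}
 u=-A-\alpha',\qquad R^2\zeta'=-B-\nabla_\Omega\alpha .
\end{equation}
The new pair has $\omega=\omega_0+u+(R'/R)\alpha+\frac12\diver_\Omega\zeta$. By \eqref{eq:RR} and \eqref{eq:choice}, the condition $\omega'+2y\tilde u=0$ reads
\begin{equation}\label{eq:alpha}
 -\alpha''+\Big(\frac{R'}R-2y\Big)\alpha'+\frac{\ell(\ell+1)-2}{2R^2}\alpha
 =(A-\omega_0)'+2yA+\frac{\diver_\Omega B}{2R^2}=:S .
\end{equation}
Here $sS\in L^2$. The weight $\varpi=N^2R^{-1}\int_0^sN^{-2}ds$ is bounded above and below, and $\varpi'+(R'/R-2y)\varpi=1/R$. Testing \eqref{eq:alpha} with $\varpi\tilde\alpha$ gives the bilinear form
\[
 \int\Big(\varpi\alpha'\tilde\alpha'+\frac{\alpha'\tilde\alpha}R+\varpi\frac{\ell(\ell+1)-2}{2R^2}\alpha\tilde\alpha\Big)ds
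\]
on $\{\alpha(0)=0,\ \alpha'\in L^2\}$. It is bounded by Hardy's inequality. It is coercive because $\int\alpha\alpha'/R=\frac12\int R'\alpha^2/R^2\ge0$. The Lax--Milgram theorem gives a solution, and $\alpha/s,\alpha',s\alpha''\in L^2$. Set $\zeta=\int_s^\infty R^{-2}(B+\nabla_\Omega\alpha)\,ds$. Hardy's inequality gives $\zeta,s\zeta',s^2\zeta''\in L^2$. Hence $Y\in\Xi$ and $u\in\dot H^1$.

By Lemmas~\ref{lem:noether} and~\ref{lem:squares},
\[
 \cQ_+[h,u]=4\iint\Big\{\tfrac12R^2|\Sigma'|^2+R^2\Big(\tilde u'-\frac{y'}y\tilde u\Big)^2+\big(\ell(\ell+1)-2\big)\tilde u^2\Big\}\,ds\,d\Omega\ge0 .
\]
Suppose equality holds. Then $\Sigma'=0$, and $\Sigma=0$ by square integrability. If $\tilde u=0$, then $\omega'=0$ and so $\omega=0$. In that case $h=-\Lie_Y\gamma$.

Otherwise $\ell=1$ and $\tilde u=y\,\mathsf e$, with $\mathsf e$ a first spherical harmonic. Consider
\[
 Y_{\mathsf e}=\mathsf e\,\partial_s+\Big(\int_s^\infty\frac{ds}{R^2}\Big)\nabla_\Omega\mathsf e
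 =\Lambda^{-1}\nabla(|x|\mathsf e)+\Big(\int_{|x|}^\infty\frac{\partial_\varrho(\Lambda^{-1})}{\varrho}\,d\varrho\Big)\nabla_\Omega\mathsf e ,
\]
where $\nabla(|x|\mathsf e)$ is a constant Euclidean vector. The second derivatives of $Y_{\mathsf e}$ are $O(|x|^{-1})$ at the origin and $O(|x|^{-3})$ at infinity, so $Y_{\mathsf e}\in\Xi$. Its variation has the form required in Lemma~\ref{lem:squares}, with lapse $y\mathsf e$, with $\Sigma=0$, and with $\omega'=-2y^2\mathsf e$ by \eqref{eq:RR}. Subtracting it returns us to the case $\tilde u=0$.
\end{proof}

\subsection{The radial harmonic and the mass constraint}
Now use the area radius $r=\psi^2|x|$, and let a prime denote $\partial_r$. Write $\gamma=b^{-1}dr^2+r^2\Omega$ with $b=1-2m/r$, and put $\vartheta=Nb^{-1/2}$. The static equations are
\begin{equation}\label{eq:TOV}
 4m'=r^2\rho,\qquad U'=\frac{m+r^3\wp/4}{r^2b},\qquad 4\vartheta'=\frac{\vartheta r(\rho+\wp)}b .
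\end{equation}
Let $r_*$ be the radius of the cluster. Its mass is $M=16\pi m(r_*)$, and $\vartheta=1$ for $r\ge r_*$. For fixed $\phi$ the solutions of \eqref{eq:TOV} form a family with parameter $\kappa=\log E_0-U(0)$, which measures the central redshift. The derivatives $\sigma_0=\partial_\kappa m$ and $u_0=\partial_\kappa(U-\log E_0)$ at fixed $r$ solve
\begin{equation}\label{eq:jacobi}
 4\sigma'=r^2\rho_Uu,\qquad(\vartheta u)'=\vartheta q\sigma,\qquad q=\frac{1+r^2\wp/2}{r^2b^2},
\end{equation}
with $\sigma_0(0)=0$ and $u_0(0)=-1$. In particular $\sigma_0/r^3$ has a positive limit at the center. Our radial test is
\begin{equation}\tag{R}\label{R}
 \partial_\kappa m(r)>0\qquad\text{for }0<r\le r_* .
\end{equation}
It is a form of the classical criterion for fluid stars \cite{HTWW}; see \cite{HL} for the rigorous turning point principle.

\begin{proposition}[Radial positivity]\label{prop:rad}
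Assume \eqref{R}. If $h\in\dot H^1$ is radial and $\cM(h,0)=0$, then $\cQ_+[h,u]>0$ for some radial $u$, unless $h=\Lie_Y\gamma$ with $Y\in\Xi$.
\end{proposition}
\begin{proof}
Write $h=2h_1b^{-1}dr^2+2h_2r^2\Omega$. Formally subtracting the variation generated by $Y=rh_2\partial_r$ leaves the variations
\[
 \sigma=rb\Big(h_1-(rh_2)'+\frac{rb'}{2b}h_2\Big),\qquad\tilde u=u-rU'h_2
\]
of $m$ and $U$. We have $\sigma/r\in L^2(dr)$ and $\tilde u\in\dot H^1$. If $\sigma=0$, then $(rh_2)'\in\dot H^1$, so $Y\in\Xi$ and $h=\Lie_Y\gamma$.

For metrics in this gauge, $\cS=-4\pi\int e^Ub^{-1/2}(4m'+r^2\wp(U))\,dr$. With $\lambda=\sigma/(rb)$, its second variation is
\[
 4\pi\int\vartheta\big(r^2\rho_U\tilde u^2-8\tilde u\sigma'-8\lambda\sigma'-3r^2(\rho+\wp)\lambda^2\big)\,dr .
\]
Integrate by parts, using \eqref{eq:TOV} and $(rb)'=1-r^2\rho/2$. This gives
\begin{equation}\label{eq:Qrad}
 \cQ_+[h,u]=4\pi\int\big(\vartheta r^2\rho_U\tilde u^2+8(\vartheta\tilde u)'\sigma-4\vartheta q\sigma^2\big)\,dr .
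\end{equation}
In the same gauge $\delta E=E\tilde u-N\lambda v_r^2/\langle v\rangle$. Since $\int wE^2dv=-N\rho_U$ and $N\int wv_r^2\,dv=\rho+\wp$,
\begin{equation}\label{eq:Mrad}
 \ip{\Gamma z}{wE}=-4\pi\int(\vartheta r^2\rho_U\tilde u+4\vartheta'\sigma)\,dr,\qquad
 \cM=-16\pi\int\chi'\sigma\,dr .
\end{equation}
Lemma~\ref{lem:noether} justifies \eqref{eq:Qrad} and \eqref{eq:Mrad} for smooth fields with compact support in $r>0$. They extend to $\dot H^1$ by continuity.

Suppose that $\cQ_+[h,u]\le0$ for all radial $u$. Then $\tilde u\mapsto\int(\vartheta\tilde u)'\sigma$ is bounded in the seminorm of $L^2(r^2|\rho_U|\,dr)$. Hence $\sigma'$ is a function that vanishes for $r>r_*$, and $\int_0^{r_*}\sigma'^2/(r^2|\rho_U|)<\infty$. It follows that $\sigma=o(r^{3/2})$ at the center. Also $\sigma=0$ for $r\ge r_*$, because $\cM=0$. Maximizing over $\tilde u$ gives
\[
 0\ge\int_0^{r_*}\vartheta\Big(\frac{4\sigma'^2}{r^2|\rho_U|}-q\sigma^2\Big)dr
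 =\int_0^{r_*}\Big(\frac{4\vartheta\sigma_0^2}{r^2|\rho_U|}\big((\sigma/\sigma_0)'\big)^2-\Big(\frac{\vartheta u_0\sigma^2}{\sigma_0}\Big)'\Big)dr ,
\]
where the equality follows from \eqref{eq:jacobi}. Both boundary terms vanish. Thus $\sigma/\sigma_0$ is constant, and it is zero at $r_*$.
\end{proof}

\subsection{From positivity to a uniform bound}
For $h\in\dot H^1$ write $\psi^{-4}h=\mathsf t-2u_h\delta$ with $\mathsf t$ trace-free. Following \cite{ADM}, define the closed, rotation-invariant subspace
\[
 \cD_0=\{(h,P)\in\cD:\ \partial_j\mathsf t_{ij}=0,\quad\tr_\gamma P=0,\quad h\perp\partial_i\gamma\ \ (i=1,2,3)\},
\]
with orthogonality in $\dot H^1$. Put $Jd=(u_h,0)$, a lapse and shift.

\begin{lemma}[Gauge slice]\label{lem:slice}
The map $\xi\mapsto d_\xi$ sends $\Xi$ onto $\cD/\cD_0$. If $(h,P)\in\cD_0$ and $h=\Lie_Y\gamma$, then $h=0$. There are $c>0$ and a compact form $\mathcal C$ such that
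\begin{equation}\label{eq:garding}
 \cQ[d+Jd]\ge c\|d\|^2-\mathcal C[d]\qquad(d\in\cD_0).
\end{equation}
\end{lemma}
\begin{proof}
At the spherical cluster $Y$ changes only $h$, and $\tau$ changes only $P$. For $h=\Lie_Y\gamma$ the divergence of $\mathsf t$ is $\Delta Y+\frac13\nabla\diver Y$. By the Fourier transform this operator maps onto $L^2$, and its kernel consists of the constant fields. These produce the tensors $\partial_i\gamma$. This proves the assertions about $h$.

The function $\tau$ produces the shift $X=-N^2\nabla_\gamma\tau$, and hence
\[
 \tr_\gamma P=-2N^{-1}\partial_i(N^2\psi^2\partial_i\tau).
\]
This is a compact perturbation of a positive multiple of $-\Delta$, so its range in $L^2$ is closed. By the Lax--Milgram theorem the range contains all bounded functions of compact support. It is therefore all of $L^2$.

With $u=u_h$ the variation of $\hat\gamma$ is $\Lambda^2\mathsf t$. At a flat metric the second-order part of $-\int\Scal\,dV$ in the direction $\mathsf t$ is
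\begin{equation}\label{eq:FP}
 \int\Big(\tfrac14|\nabla\mathsf t|^2-\tfrac18|\nabla\tr\mathsf t|^2-\tfrac12\big|\diver\mathsf t-\tfrac12\nabla\tr\mathsf t\big|^2\Big).
\end{equation}
By \eqref{eq:conf} and Lemma~\ref{lem:cont}, $\cQ_+[h,u_h]$ therefore equals $\int\Lambda(\frac12|\nabla\mathsf t|^2+4|\nabla u_h|^2)$ plus a compact form. Add $\cQ_-[P,0]$ from \eqref{eq:split}, which is coercive for trace-free $P$.
\end{proof}

The next statement allows the cluster to move. This will give the theorem for rotating clusters.

\begin{proposition}[Coercivity]\label{prop:coer}
Let the spherical cluster satisfy Assumption~\ref{ass:iso}. Then \eqref{eq:coer} holds for all nonradial $\tilde d\in\cD_0$. If it also satisfies \eqref{R}, there is $\delta_0>0$ such that \eqref{eq:coer} holds on all of $\cD_0$, with uniform constants, for every cluster within distance $\delta_0$.
\end{proposition}
\begin{proof}
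Let $\cQ^0,\cM^0$ belong to the spherical cluster. Take $d=(h,P)\in\cD_0$, $d\neq0$, with $\cM^0(d)=0$. Assume that $d$ is nonradial or that \eqref{R} holds. We claim that
\begin{equation}\label{eq:strict}
 \cQ^0[d+\nu]>0\quad\text{for some }\nu .
\end{equation}
The functional $\cM^0$ sees only the mean $h^{(0)}$. By Lemma~\ref{lem:slice}, no nonzero component $h^{(\ell)}$ is of the form $\Lie_Y\gamma$. Propositions~\ref{prop:nonrad} and~\ref{prop:rad} give $u^{(\ell)}$ with $\cQ_+[h^{(\ell)},u^{(\ell)}]>0$ for each nonzero component. Put $u^{(\ell)}=0$ for the others. For $\nu=(\sum_{\ell\le n}u^{(\ell)},0)$,
\[
 \cQ^0[d+\nu]=\sum_{\ell\le n}\cQ_+[h^{(\ell)},u^{(\ell)}]+\cQ_-[P,0]+o(1)\qquad(n\to\infty).
\]
This proves \eqref{eq:strict}.

If the proposition fails, there are clusters tending to the spherical one and unit vectors $d_n\in\cD_0$ with
\[
 V^n(d_n)+n\cM^n(d_n)^2\le1/n .
\]
For the first assertion the sequence of clusters is constant and $d_n$ is nonradial. By Lemma~\ref{lem:cont}, $\cQ^n\to\cQ^0$ and $\cM^n\to\cM^0$ in norm. Pass to a subsequence with $d_n\rightharpoonup d$. Since $V^n(d_n)\ge\cQ^n[d_n]\ge-C$, we have $\cM^0(d)=0$. Choose $\nu$ as in \eqref{eq:strict} if $d\ne0$, and $\nu=0$ otherwise. Put $e_n=d_n-d$. The sequence $z_n=d_n+\nu+Je_n$ is bounded, and \eqref{eq:garding} gives
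\[
 \frac1n\ge\cQ^n[z_n]=\cQ^0[d+\nu]+\cQ^0[e_n+Je_n]+o(1)\ge\cQ^0[d+\nu]+c\|e_n\|^2+o(1).
\]
If $d\ne0$, the first term on the right is positive. If $d=0$, then $\|e_n\|=1$. Either case is a contradiction.
\end{proof}

\begin{theorem}[Spherical clusters without symmetry]\label{thm:sph}
Every cluster satisfying Assumption~\ref{ass:iso} is linearly stable under nonradial perturbations. In particular the data of every growing mode are radial modulo pure gauge. If \eqref{R} holds, the cluster is linearly stable under all perturbations.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:slice} moves any data into $\cD_0$. For nonradial data we can take $\xi$ nonradial. Apply Propositions~\ref{prop:coer} and~\ref{prop:test}. The spherical mean commutes with the linearized equations, which gives the statement about modes.
\end{proof}

\subsection{The King model and the polytropes}
Suppose that
\begin{equation}\label{eq:k}
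 \varepsilon^{1-k}\phi'(\varepsilon)\to c>0\quad\text{as }\varepsilon\downarrow0,\qquad 0<k<3/2 .
\end{equation}
This includes the polytropes $\phi=\varepsilon_+^k$ and the King model $\phi=(e^\varepsilon-1)_+$. When $\phi(\varepsilon)\ge C\varepsilon^k$ near zero with $0<k<3/2$, the static solution has finite radius for every $\kappa>0$; see \cite{RR} and \cite[Proposition~3.1]{Rein}. Let $\kappa_*$ be the infimum of the positive critical points of $M(\kappa)$, or $\infty$ if there are none.

\begin{proposition}[Range of the radial test]\label{prop:range}
Under \eqref{eq:k} we have $\kappa_*>0$, and \eqref{R} holds for $0<\kappa<\kappa_*$.
\end{proposition}
\begin{proof}
Put $n=k+3/2$ and $Y=\log E_0-U$. As $Y\downarrow0$ we have $-\rho_U\sim c_1nY^{n-1}$, $\rho\sim c_1Y^n$ and $\wp=O(Y^{n+1})$, with $c_1>0$. Rescale by
\[
 r=\kappa^{(1-n)/2}\bar r,\qquad Y=\kappa\bar Y,\qquad m=\kappa^{(3-n)/2}\bar m,\qquad\sigma_0=\kappa^{(1-n)/2}\bar\sigma .
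\]
As $\kappa\to0$, the Volterra forms of \eqref{eq:TOV} and \eqref{eq:jacobi} converge to those of the Lane--Emden system
\[
 4\bar m'=c_1\bar r^2\bar Y_+^n,\qquad\bar Y'=-\bar m/\bar r^2,\qquad\bar Y(0)=1,
\]
and of its linearization. Hence $\bar Y$, $\bar m/\bar r^3$ and $\bar\sigma/\bar r^3$ converge uniformly on bounded intervals. The limit has finite radius because $n<5$. Its scaling symmetry gives $2\bar\sigma=(3-n)\bar m+(n-1)\bar r\bar m'$, which is positive since $1<n<3$. Thus \eqref{R} holds for small $\kappa$.

Since $\rho(r_*)=0$, we have $16\pi\sigma_0(r_*)=M'(\kappa)$. This gives $\kappa_*>0$. Both $r_*$ and $\sigma_0/r^3$ depend continuously on $\kappa$. At a first value $\kappa<\kappa_*$ where \eqref{R} fails, $\sigma_0\ge0$ would have a zero in $(0,r_*)$. There $\sigma_0'=0$, and so $u_0=0$. Uniqueness for \eqref{eq:jacobi} contradicts $u_0(0)=-1$.
\end{proof}

\section{The rotating cluster}\label{sec:rot}

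A rotating cluster depends on $L$ as well as on $E$, and it drags the inertial frames. Its metric is neither static nor spherical, and the splitting \eqref{eq:split} fails. Under axisymmetric perturbations the corrected equations and the bound \eqref{eq:V} survive, because $L$ is still conserved.

\begin{theorem}[Axisymmetric stability]\label{thm:rot}
Let a spherical cluster satisfy Assumption~\ref{ass:iso} and \eqref{R}. There are $\delta_1,C>0$ such that every axisymmetric cluster within distance $\delta_1$ satisfies
\[
 [\Psi(t)]\le C[\Psi(0)]
\]
for every axisymmetric solution of its linearized equations and all $t$. Every axisymmetric mode with $\operatorname{Re}\lambda\ne0$ has pure gauge data.
\end{theorem}
\begin{proof}
Averaging over rotations in Lemma~\ref{lem:slice} shows that, for the spherical cluster, $\xi\mapsto d_\xi$ maps the axisymmetric part of $\Xi$ onto that of $\cD/\cD_0$. By Lemma~\ref{lem:noether} this map depends continuously on the cluster. Surjective operators form an open set. Thus for a nearby axisymmetric cluster all axisymmetric data can be moved into the fixed space $\cD_0$. Proposition~\ref{prop:coer} gives \eqref{eq:coer} there, and Proposition~\ref{prop:test} applies with uniform constants.
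\end{proof}

The theorem places no sign condition on the dependence on $L$ and requires no reflection symmetry. The construction in \cite{AKR} works near the Newtonian limit. The estimates of Section~\ref{sec:sph} give rotating clusters at every redshift.

\begin{theorem}[Existence]\label{thm:exist}
Let a spherical cluster satisfy Assumption~\ref{ass:iso}, and let $\Theta$ be smooth and bounded. For small $|\epsilon|$ there is an axisymmetric cluster with
\[
 F=\varphi(a_\epsilon E)\big(1+\epsilon\Theta(L)\big),\qquad a_\epsilon\to1,
\]
which converges to the spherical cluster as $\epsilon\to0$. If $L\Theta(L)>0$ for $L\neq0$, its angular momentum $\iint LF\,dx\,dp$ is nonzero for small $\epsilon\ne0$.
\end{theorem}

The proof is in Appendix~\ref{app}. Together with Proposition~\ref{prop:range} and Theorems~\ref{thm:sph} and~\ref{thm:rot}, it gives explicit families.

\begin{corollary}[King and polytropic clusters]
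Assume \eqref{eq:k} and $0<\kappa<\kappa_*$. The spherical cluster is linearly stable under all perturbations. For small $|\epsilon|$ the rotating clusters of Theorem~\ref{thm:exist} are linearly stable under axisymmetric perturbations.
\end{corollary}

The distance $\delta_1$ comes from compactness and is not explicit. We do not claim that \eqref{R} is necessary for stability, since \eqref{eq:V} discards particle invariants. Nonaxisymmetric perturbations of a rotating cluster do not conserve $L$, and their behavior remains open. For rotating fluid stars they have negative energy directions at large azimuthal number \cite{Friedman}.

\appendix
\section{Construction of the rotating clusters}\label{app}

We prove Theorem~\ref{thm:exist} by adding a gauge term to the stationary action, as in DeTurck's method. All fields are time independent, axisymmetric and invariant under $x\mapsto-x$. Let $\Xi_s\subset\Xi$ be the fields with this symmetry and $\tau(0)=0$. Then $\xi(0)=0$, so fields of compact support are dense in $\Xi_s$ by Hardy's inequality. We use the standard fact that $\Delta$ is an isomorphism from $\cW$ onto $\cW'=\jx^{-2}L^4$ \cite{Bartnik}. Note that $\cW\subset\dot H^1$ and $\cW'\subset L^{6/5}$.

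\paragraph{The gauge operator.}
For a variation $\bk$ of $\bg_0$, with components $(h,u,X)$, put $\mathsf s=\psi^{-4}h+2u\delta$ and
\[
 (\cB\bk)_0=\psi^{-4}\partial_i\bk_{i0},\qquad(\cB\bk)_i=\partial_j\mathsf s_{ij}-\tfrac12\partial_i\mathsf s_{jj}.
\]
This agrees to leading order with the divergence of $\bar\bk=\bk-\frac12\bg_0\tr_{\bg_0}\bk$. We have
\begin{equation}\label{eq:B}
 \cB\Lie_\xi\bg_0=\big(-\psi^{-4}\partial_i(N^2\partial_i\tau),\ \Delta Y-\nabla(Y\cdot\nabla\log\Lambda)\big).
\end{equation}
This is a compact perturbation of an isomorphism from $\Xi_s$ onto the symmetric fields in $L^2$. We show that it is injective.

If the second component vanishes, the curl of $Y$ is harmonic and lies in $\dot H^1$. Thus $Y=\nabla\varsigma$. The function $\Delta\varsigma-\nabla\varsigma\cdot\nabla\log\Lambda$ is constant and lies in $\dot H^1$, so it is zero. Both $\tau$ and $\varsigma$ are therefore even, $O(\jx^{3/2})$ solutions of an equation $\partial_i(A\partial_i\,\cdot)=0$, with $A=N^2$ or $\Lambda^{-1}$. The component of degree zero of such a solution is constant. A nonzero regular component of degree $\ell\ge2$ increases in modulus by the maximum principle, so it grows like $|x|^\ell$. Hence $\xi=0$, and \eqref{eq:B} is an isomorphism.

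\paragraph{The reduced equation.}
Let $\cI_{a,\epsilon}$ be the action \eqref{eq:I} for the profile $\varphi(aE)(1+\epsilon\Theta)$. Take $\cB^*$ with respect to the pairing of one-forms defined by $\bg_0$ and its volume. We solve
\begin{equation}\label{eq:red}
 \cI'_{a,\epsilon}[\bg_0+\bk]+\cB^*\cB\bk=0,\qquad u(0)+\log a=0
\end{equation}
for $(\bk,a)\in\cW\times\R$. The left side is a $C^1$ map into $\cW'\times\R$. For the matter term this follows from the proof of Lemma~\ref{lem:cont}, since replacing $E$ by $aE$ only rescales $(N,\beta)$. Formula \eqref{eq:FP} holds in any dimension and signature, and the gauge term cancels its last square. The principal part of the linearization is thus $\Delta\bar\bk$ times an invertible matrix. The remaining terms are compact, so the linearization at $(\bk,a,\epsilon)=(0,1,0)$ has index zero.

Let $(\bk,\dot a)$ lie in its kernel. Test with $\Lie_\xi\bg_0$ and use the derivative of \eqref{eq:bianchi} in $(\bg,a)$. Since \eqref{eq:B} is onto, $\cB\bk=0$. With $P=\delta\Pi[\bk]$, the equation becomes
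\[
 \cQ(z,\tilde z)=\dot a\ip{wE}{\Gamma\tilde z}\quad\text{for all }\tilde z,\qquad u(0)+\dot a=0 .
\]
Consider first the radial part. By \eqref{eq:Qrad} and \eqref{eq:Mrad}, the pair $(\sigma,\tilde u+\dot a)$ solves \eqref{eq:jacobi} and vanishes at the center. It is therefore zero. Decay of $\tilde u$ gives $\dot a=0$, and the radial part of $(h,u)$ is generated by some $Y$. A radial shift has the form $-N^2\nabla_\gamma\tau$, so the whole radial part is a variation $z_\xi$.

The nonradial part, with $g=0$, satisfies the constraints and has $\cE=\cM=0$. Its data are pure gauge by Propositions~\ref{prop:coer} and~\ref{prop:test}. After subtracting some $z_\xi$ we are left with $\nu=(u,X)\in\ker\cQ$ and $\Gamma\nu=0$. Testing with $\tilde P$ gives $\Lie_X\gamma=0$, so $X\in\dot H^1$ vanishes. Then $u=0$ in the occupied ball. Testing with conformal variations of $\gamma$ gives $\Delta_\gamma(Nu)=0$, because the terms of order zero are supported in that ball. Hence $u=0$.

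We have shown that $\bk=\Lie_\xi\bg_0$. By averaging we may take $\xi\in\Xi_s$, and \eqref{eq:B} gives $\xi=0$. The implicit function theorem now provides a $C^1$ curve $(\bk_\epsilon,a_\epsilon)$ of solutions of \eqref{eq:red}. Interior Schauder estimates give $\bg=\bg_0+\bk_\epsilon\in C^2$.

Test \eqref{eq:red} with $\Lie_\xi\bg$. By \eqref{eq:bianchi}, $\cB\bk_\epsilon$ has zero pairing with $\cB\Lie_\xi\bg$ for all $\xi\in\Xi_s$. For small $\epsilon$ these fields still fill the symmetric part of $L^2$. Thus $\cB\bk_\epsilon=0$, and $\bg$ solves the stationary Einstein--Vlasov system. The weight $w=-a_\epsilon\varphi'(a_\epsilon E)(1+\epsilon\Theta)$ is nonnegative and converges in the norm of Assumption~\ref{ass:cluster}, by continuity of dilations in $L^1$.

\paragraph{The angular momentum.}
Let $\eta=x^1\partial_2-x^2\partial_1$, and let $-\omega(r)\eta$ be the component of degree one of $\partial_\epsilon\beta$ at $\epsilon=0$. Differentiate $\cI'=0$ in $\epsilon$ and test with the shift $-\tilde\omega(r)\eta$, for which $\delta E=\tilde\omega L$. By symmetry no other component contributes, and
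\[
 \int N^{-1}|\eta|_\gamma^2\,\nabla\omega\cdot\nabla\tilde\omega\,dV_\gamma+\iint wL^2\omega\tilde\omega\,dx\,dp=\iint\varphi\,L\Theta(L)\,\tilde\omega\,dx\,dp .
\]
This is Hartle's equation for frame dragging \cite{Hartle}. It has the form $-(A\omega')'+B\omega=j$, where $A$ is comparable to $r^4$, the functions $B,j\ge0$ are supported in the cluster, and $j\not\equiv0$. Testing with the negative part of $\omega$ gives $\omega\ge0$. The strong maximum principle gives $\omega>0$. The derivative of the angular momentum at $\epsilon=0$ is $\int(j-B\omega)\,dr$. This equals the constant value of $-A\omega'$ outside the cluster, which is positive because $\omega$ is positive and decays. The proof is complete. \qed

\end{document}
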